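# Absence of eigenvalues on universal covers of surfaces and for periodic operators on hyperbolic 3-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplacian on the universal cover of a closed surface with infinite fundamental group has no $L^2$ eigenfunction. The smooth metric is arbitrary, and any bounded periodic potential may be added. We also prove that Schrödinger operators on $\mathbb H^2$ and $\mathbb H^3$ with bounded potentials invariant under a lattice have no eigenvalues. The main tool is that the von Neumann dimension of an eigenspace cannot decrease under a class of non-unitary flat twists.

## 1. Introduction

### Previous results

When can a Laplacian or Schrödinger operator on a complete negatively curved manifold have an $L^2$ eigenfunction?

For asymptotically hyperbolic ends and decaying potentials the question is well understood. Mazzeo [Ma] excluded eigenvalues above $(n-1)^2/4$, Kumura [Km] found the sharp curvature decay for this, and Bouclet [Bo] excluded the threshold itself. Bouclet shows that an eigenfunction decays super-exponentially and then applies unique continuation at infinity.

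Without asymptotic hypotheses much less is known. Vasy and Wunsch [VW] exclude super-exponentially decaying eigenfunctions on simply connected manifolds of pinched negative curvature and bounded geometry. Results on all $L^2$ eigenfunctions need additional structure, such as special convex functions, homogeneity or asymptotic harmonicity [X, DG, BMP].

The basic examples without asymptotics are universal covers of closed manifolds. Sunada asked whether such a cover, when noncompact, can carry an $L^2$ eigenfunction. In higher dimensions it can; see [KOS, Ko].

For the group $\mathbb Z^n$, Floquet theory applies. Thomas [T] excluded eigenvalues for periodic potentials, and Morame [Mo] for periodic metrics on $\mathbb R^2$; see the survey [Ku]. For bounded ergodic potentials on $\mathbb R^n$ with $n\le3$, Bourgain and Klein [BK] proved continuity of the integrated density of states. For nonabelian groups, the band structure theorem of Brüning and Sunada [BS] allows bands that degenerate to eigenvalues. For graphs, eigenvalues were recently excluded on regular hyperbolic tilings [RT] and on maximal abelian covers of regular graphs [LMST].

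To my knowledge, the question was open for closed surfaces of variable negative curvature, and for general periodic potentials on $\mathbb H^2$ and $\mathbb H^3$.

### Results

Potentials may be complex valued unless stated otherwise. Operators have domain $H^2$, and $\Delta\le0$. Manifolds are connected.

**Theorem A.** *Let $M$ be a closed surface with infinite fundamental group and any smooth metric, and let $V\in L^\infty(M)$. Then $-\Delta+V$ has no eigenvalue on $L^2(X)$, where $X$ is the universal cover.*

*If $M$ is orientable, the same holds for every normal cover $X$ with the following property:*

$(*)$ *some nonzero real harmonic 1-form on $M$, all of whose zeros are nondegenerate, is exact on $X$.*

Property $(*)$ holds for the maximal abelian cover and for every normal cover above it. Indeed, the canonical system of a Riemann surface of positive genus has no base points. By Bertini's theorem some holomorphic 1-form has only simple zeros, and we take its real part.

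**Theorem B.** *Let $n\in\{2,3\}$.*

1. *If $V\in L^\infty(\mathbb H^n)$ is invariant under a lattice in $\operatorname{Isom}(\mathbb H^n)$, cocompact or not, then $-\Delta+V$ has no eigenvalue.*
2. *Let $M$ be a closed 3-manifold whose smooth metric is conformal to a hyperbolic one, and let $V\in L^\infty(M)$. Then $-\Delta+V$ has no eigenvalue on the universal cover.*
3. *Let $\operatorname{Isom}(\mathbb H^n)$ act on a standard probability space $\Omega$, preserving the measure. Let $V$ be bounded and measurable on $\Omega\times\mathbb H^n$, with $V_{g\omega}(gx)=V_\omega(x)$. Then each fixed $\lambda$ is almost surely not an eigenvalue of $-\Delta+V_\omega$.*

For real $V$, part 3 says that the integrated density of states is continuous. On surfaces we also obtain a modulus of continuity. Here $\operatorname{Tr}$ is the trace per fundamental domain, defined in §2.

**Theorem C.** *Let $X\to M$ satisfy $(*)$ and have nonamenable deck group, and let $V\in L^\infty(M)$ be real. For every $E_0$ there is $C$ such that*
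$$\operatorname{Tr}\mathbf 1_{[\lambda-\varepsilon,\lambda+\varepsilon]}(-\Delta+V)\le \frac{C}{\log(1/\varepsilon)}\qquad(|\lambda|\le E_0,\ 0<\varepsilon\le\tfrac12).$$

For the self-adjoint operators in Theorems A and B(1)–(2), the RAGE theorem now shows that every Schrödinger wave leaves every compact set in time average. We do not prove absolute continuity. We also do not treat $n\ge4$, or arbitrary metrics in dimension three.

### Method

We do not try to improve the decay of a given eigenfunction. We show instead that the *dimension* of an eigenspace survives conjugation by exponentially growing, matrix-valued weights (§3). We then find weights for which the conjugated Laplacian has too few small singular values.

This replaces Thomas's complex quasimomenta. On surfaces the weights are exponentials of harmonic Morse functions (§4), which are familiar from the Calderón problem [Bu, GT]. On $\mathbb H^3$ they are large holomorphic representations of $PSL_2(\mathbb C)$ (§5). We reach these from the trivial representation by a variant of bending [JM], along the walls of a right-angled tiling.

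An algebraic relative of §3 is Lück's twisting problem [L2], solved for sofic groups in [BJ]. It concerns matrices over group rings, and we do not use it.

## 2. Von Neumann dimension

Let $X\to M$ be a normal cover of a closed Riemannian manifold, with infinite deck group $\Lambda$ and bounded fundamental domain $\mathcal F$. Let $\Lambda$ act on a standard probability space $\Omega$, preserving the measure. We work in the spaces $L^2(\Omega\times X;E)$, where $E$ is a Hermitian bundle lifted from $M$.

An operator is *equivariant* if it is a measurable family $(A_\omega)$ with $A_{\gamma\omega}=\gamma A_\omega\gamma^{-1}$. The bounded equivariant operators form a von Neumann algebra with the faithful normal semifinite trace
$$\operatorname{Tr}A=\mathbb E\operatorname{tr}(\mathbf 1_{\mathcal F}A_\omega\mathbf 1_{\mathcal F}).$$
See [LPV], and [L1, Chapters 1–3] for the dimension calculus. A *module* is the range of an equivariant orthogonal projection. Its *dimension* is the trace of that projection.

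For a closed, densely defined equivariant operator $A$, put
$$N_A(r)=\operatorname{Tr}\mathbf 1_{[0,r]}(|A|).$$
We use three standard facts.

* **(D1)** If $A$ is bounded and equivariant on a module $\mathcal K$, then $\dim\mathcal K=\dim\ker A|_{\mathcal K}+\dim\overline{A\mathcal K}$.
* **(D2)** If $\|Av\|\le r\|v\|$ on a module $\mathcal K$, then $\dim\mathcal K\le N_A(r)$. This holds because $\mathbf 1_{[0,r]}(|A|)$ is injective on $\mathcal K$.
* **(D3)** If $N_A(r)<\infty$ for some $r>0$, then $N_A(r)\to\dim\ker A$ as $r\downarrow0$.

Fix a bounded measurable scalar function $q$ with $q(\gamma\omega,\gamma x)=q(\omega,x)$, and put $L=-\Delta+q$. Our aim is to show that $\dim\ker L=0$. By faithfulness of the trace, this means that $\ker L_\omega=0$ almost surely.

For a smooth $\Lambda$-invariant matrix-valued 1-form $\alpha$, set
$$\Delta_\alpha v=\Delta v+2\alpha^j\nabla_jv+(\nabla^j\alpha_j+\alpha^j\alpha_j)v,\qquad L_\alpha=-\Delta_\alpha+q .$$
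On any open set where an invertible matrix function $U$ satisfies $dU=U\alpha$, we have
$$L_\alpha=U^{-1}LU. \tag{2.1}$$

Spectral projections of $\Delta$ on bounded intervals have smooth kernels, so $N_\Delta(r)<\infty$. Since
$$\|v\|_{H^2}\le C(\|L_\alpha v\|+\|v\|),$$
(D2) gives $N_{L_\alpha}(r)<\infty$ for all $r$.

## 3. Kernels persist under twisting

Fix $o\in X$. A *twist of rank $d$* is a smooth $\Lambda$-invariant $M_d(\mathbb C)$-valued 1-form $\alpha$ such that, for every $z\in\mathbb C$, the problem
$$dU_z=zU_z\alpha,\qquad U_z(o)=1$$
has a solution $U_z:X\to GL_d(\mathbb C)$. Solving along a path shows that $U_z(x)$ is entire in $z$, with $U_0=1$.

**Theorem 3.1.** *For every twist $\alpha$ of rank $d$,*
$$\dim\ker L_\alpha\ge d\,\dim\ker L .$$

We prove this to every finite order at $z=0$, and then pass to $z=1$ by a Schwarz lemma.

For a holomorphic family $A(z)$ of bounded equivariant operators on a module $\mathcal K$, let $k_J(A)$ be the dimension of the kernel of $A$ acting on $\mathcal K[z]/(z^J)\cong\mathcal K^J$.

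### 3.1. Reduction to finite trace

Write
$$A(z)=L_{z\alpha}(1-\Delta)^{-1}=1+K(z).$$
Here $K(z)$ is a first order operator with bounded coefficients, polynomial in $z$, composed with $(1-\Delta)^{-1}$.

Fix $r>0$ and put $Q=\mathbf 1_{[0,E]}(-\Delta)$. For large $E$ we have $\|K(z)(1-Q)\|\le\frac12$ whenever $|z|\le r$. In block form with respect to $Q$ and $1-Q$, the block $A_{22}$ is then invertible, and
$$A=\begin{pmatrix}1&A_{12}A_{22}^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}S&0\\0&A_{22}\end{pmatrix}
\begin{pmatrix}1&0\\A_{22}^{-1}A_{21}&1\end{pmatrix},\tag{3.1}$$
where $S=A_{11}-A_{12}A_{22}^{-1}A_{21}$.

The family $S$ is holomorphic near $\{|z|\le r\}$ and acts on $\operatorname{ran}Q$, a module of finite dimension. Moreover
$$\dim\ker S(z)=\dim\ker L_{z\alpha},\qquad k_J(S)=k_J(A). \tag{3.2}$$

### 3.2. A Schwarz lemma

**Lemma 3.2.** *Let $S(z)$ be a holomorphic family of bounded equivariant operators, defined near the closed unit disc, on a module of dimension $m<\infty$. If $k_J(S)\ge\delta J$ for all $J$, then $\dim\ker S(z)\ge\delta$ for $0<|z|<1$.*

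*Proof.* We divide out Blaschke–Potapov factors. Put $S_0=S$. Let $P_j$ be the projection onto $\ker S_j(0)$, and set
$$B_j(z)=1-P_j+zP_j,\qquad S_{j+1}=S_jB_j^{-1}.$$
Each $S_{j+1}$ is holomorphic. Since $B_j$ is unitary on $|z|=1$, the maximum principle gives $\|S_j(z)\|\le a:=\max_{|w|=1}\|S(w)\|$ on the disc.

Suppose $S_ju\equiv0 \pmod{z^J}$. Then $u(0)\in\operatorname{ran}P_j$, so $B_ju=zv$, and $S_{j+1}v\equiv0\pmod{z^{J-1}}$. The kernel of $u\mapsto v \bmod z^{J-1}$ is contained in $z^{J-1}\operatorname{ran}P_j$. By (D1),
$$k_J(S_j)\le\operatorname{Tr}P_j+k_{J-1}(S_{j+1}).$$
Iterating gives $\sum_{j<J}\operatorname{Tr}P_j\ge\delta J$.

Fix $0<|z|<1$ and put $B=B_{J-1}(z)\cdots B_0(z)$. Then $S(z)=S_J(z)B$ and $|z|^J\le|B|\le1$. The Fuglede–Kadison determinant $\exp\operatorname{Tr}\log|\cdot|$ is multiplicative on invertible operators [FK]. Hence, for $0<\varepsilon<1$,
$$\delta J\log\frac1{|z|}\le-\operatorname{Tr}\log|B|\le N_B(\varepsilon)\,J\log\frac1{|z|}+m\log\frac1\varepsilon .$$
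By (D2), $N_B(\varepsilon)\le N_{S(z)}(a\varepsilon)$. Divide by $J$ and let $J\to\infty$ to get $N_{S(z)}(a\varepsilon)\ge\delta$. Now let $\varepsilon\to0$. ∎

### 3.3. Persistence to finite order

Fix $J\ge1$. Give $\mathbb V=\mathbb C^d[z]/(z^J)$ the Euclidean norm on coefficients. Let $\beta=z\alpha$, regarded as an $\operatorname{End}(\mathbb V)$-valued form. Then $k_J(A)=\dim\ker L_\beta$.

**Lemma 3.3.** $\dim\ker L_\beta\ge dJ\dim\ker L$.

*Proof.* We may assume $J\ge2$. Let $t>0$ be small. Constants below may depend on $J$, but not on $t$. The plan is to gauge away $t\beta$ outside a random set of density $O(t)$.

*Step 1: a bounded invariant gauge.* Consider the nilpotent group
$$\mathsf G=\{1+a_1z+\dots+a_{J-1}z^{J-1}:a_j\in M_d(\mathbb C)\}\subset GL(\mathbb V).$$
Use the real and imaginary parts of the entries of the $a_j$ as coordinates. Lebesgue measure is bi-invariant.

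Let $\mathsf G_{\mathbb Z}$ be the subgroup with integer coordinates. Reducing $a_1,a_2,\dots$ in turn shows that the half-open unit cube $\mathsf Q$ meets each coset $\mathsf G_{\mathbb Z}g$ exactly once. So $Y=\mathsf G_{\mathbb Z}\backslash\mathsf G$ carries a right-invariant probability measure.

Let $U(x)\in\mathsf G$ be the Taylor polynomial of $z\mapsto U_{tz}(x)$. Then $dU=tU\beta$. By uniqueness for this equation, $U(\gamma x)=\sigma(\gamma)U(x)$ for a homomorphism $\sigma:\Lambda\to\mathsf G$.

Let $\Lambda$ act on $Y$ by $\gamma y=y\sigma(\gamma)^{-1}$, and replace $\Omega$ by $\Omega\times Y$. This changes neither $\dim\ker L$ nor $N_{L_\beta}$.

Let $W(y,x)\in\mathsf Q$ represent the coset $yU(x)$. Then $W(\gamma y,\gamma x)=W(y,x)$, and $W$ and $W^{-1}$ are uniformly bounded. For fixed $x$, the point $W(y,x)$ is uniformly distributed in $\mathsf Q$.

*Step 2: the jump set.* Put $\ell=\operatorname{dist}(W,\partial\mathsf Q)$. Where $\ell>0$, the function $W(y,\cdot)$ is locally a constant left multiple of $U$. So on that set
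$$dW=tW\beta,\qquad |dW|\le C_0t,\qquad|\nabla dW|\le Ct,$$
where we take $C_0\ge1$. Following a geodesic until $W$ first reaches $\partial\mathsf Q$ shows that $\ell$ is $C_0t$-Lipschitz in $x$.

The invariant sets $\Sigma_j=\{\ell\le jC_0t\}$ therefore have two properties:

* the unit neighbourhood of $\Sigma_j$ in the $x$ variable lies in $\Sigma_{j+1}$;
* $\mathbb E\operatorname{vol}(\Sigma_j\cap\mathcal F)\le C_jt$.

Choose a smooth function $\chi_t$ with values in $[0,1]$, compactly supported in the open cube. We require that it equal $1$ at distance at least $C_0t$ from the boundary, and that its derivatives of order $k\le2$ be $O(t^{-k})$. Then $\chi=\chi_t(W)$ is invariant, smooth in $x$, zero near $\{\ell=0\}$, and equal to $1$ off $\Sigma_1$. The chain rule gives $|\nabla\chi|+|\Delta\chi|\le C$.

*Step 3: most solutions are very small near the jumps.* Let $\mathcal E=\ker L\otimes\mathbb V$, which has dimension $dJ\dim\ker L$. Interior elliptic estimates give
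$$|u(x)|+|\nabla u(x)|\le C\|u\|_{L^2(B(x,1))}\tag{3.3}$$
for solutions of $L_\omega u=0$.

Let $P'_j$ be the projection onto the closure of $\mathbf 1_{\Sigma_{j+1}}\mathcal E$. By (3.3), each fibre of $\mathbf 1_{\Sigma_j}P'_j$ maps $L^2(X)$ to $L^\infty(X)$ with norm at most $C$. Its integral kernel therefore satisfies $\int|k(x,x')|^2dx'\le C\mathbf 1_{\Sigma_j}(x)$. Thus
$$\operatorname{Tr}(P'_j\mathbf 1_{\Sigma_j}P'_j)=\operatorname{Tr}(\mathbf 1_{\Sigma_j}P'_j\mathbf 1_{\Sigma_j})\le C_jt .$$

Let $\Pi_j$ be the spectral projection of $P'_j\mathbf 1_{\Sigma_j}P'_j$ on $(t^{1/2},\infty)$. Its trace is at most $C_jt^{1/2}$. If $u\in\mathcal E$ and $\Pi_j\mathbf 1_{\Sigma_{j+1}}u=0$, then
$$\|\mathbf 1_{\Sigma_j}u\|\le t^{1/4}\|\mathbf 1_{\Sigma_{j+1}}u\|.$$
Impose these conditions for $j=2,\dots,4J+1$. By (D1) we obtain a submodule $\mathcal E_t\subset\mathcal E$ with
$$\dim\mathcal E_t\ge\dim\mathcal E-Ct^{1/2},\qquad\|\mathbf 1_{\Sigma_2}u\|\le t^J\|u\|\quad(u\in\mathcal E_t).$$

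*Step 4: rescaling.* For $u\in\mathcal E_t$ put $v=W^{-1}\chi u$. Then $v\in H^2$ and $\|v\|\ge c\|u\|$. By (2.1), $L_{t\beta}v=W^{-1}[L,\chi]u$. Squaring (3.3) and integrating over $\Sigma_1$ gives
$$\|L_{t\beta}v\|\le C\|\mathbf 1_{\Sigma_2}u\|\le Ct^J\|v\|.$$

The dilation $D_t:p(z)\mapsto p(tz)$ of $\mathbb V$ satisfies
$$L_\beta=D_t^{-1}L_{t\beta}D_t,\qquad \|D_t\|\le1,\qquad\|D_t^{-1}\|\le t^{1-J}.$$
Hence $v'=D_t^{-1}v$ satisfies $\|L_\beta v'\|\le Ct\|v'\|$. The map $u\mapsto v'$ is equivariant, bounded and bounded below. By (D1) and (D2),
$$N_{L_\beta}(Ct)\ge\dim\mathcal E-Ct^{1/2}.$$
Let $t\to0$ and use (D3). ∎

*Proof of Theorem 3.1.* Take $r=2$ in §3.1. By (3.2) and Lemma 3.3, $k_J(S)\ge Jd\dim\ker L$ for all $J$. Apply Lemma 3.2 to $z\mapsto S(2z)$ at $z=\frac12$. ∎

## 4. Surfaces

Let $M$ be an oriented surface, and let $\alpha$ be a harmonic form as in $(*)$. Write $\alpha=d\varphi$ on $X$ with $\varphi(o)=0$. Every multiple $\tau\alpha$ is a twist of rank one, with $U_z=e^{z\tau\varphi}$. No potential appears in this section, so we take $\Omega$ to be a point.

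**Proposition 4.1.** *There is a sequence $\tau\to+\infty$ along which $N_{\Delta_{\tau\alpha}}(R)\to0$ for every $R>0$. If $\inf\operatorname{spec}(-\Delta)>0$, then for each $R$ we have $N_{\Delta_{\tau\alpha}}(R)=0$ for all large $\tau$ in the sequence.*

Put $\nu=*\alpha$. The form $\eta=\alpha+i\nu$ is holomorphic with simple zeros. Let $Z\subset M$ be its zero set, which is empty in genus one, and let $\widetilde Z\subset X$ be its preimage.

On functions, $-\Delta=2\bar\partial^*\bar\partial$. On $(0,1)$-forms $\bar\partial^*$ is elliptic, so
$$\|f\|_{H^1}\le C(\|f\|+\|\bar\partial^*f\|).\tag{4.1}$$

### 4.1. Choice of $\tau$

Take a basis $c_1,\dots,c_N$ of $H_1(M,Z;\mathbb Z)$, and dual closed real 1-forms $e_j$ compactly supported in $M\setminus Z$. Put $\kappa=1/(2N)$, so that $\kappa\le\frac14$.

By Dirichlet's simultaneous approximation theorem, there are arbitrarily large $\tau$ with
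$$\tau\int_{c_j}\nu\equiv\epsilon_j\pmod{2\pi},\qquad|\epsilon_j|\le2\pi\tau^{-2\kappa}\qquad(1\le j\le N).$$
We use only these $\tau$. Let $\epsilon=\sum\epsilon_je_j$. All relative periods of $\tau\nu-\epsilon$ lie in $2\pi\mathbb Z$, so
$$\tau\nu=d\theta+\epsilon,\qquad\theta:M\to\mathbb R/2\pi\mathbb Z,\qquad\theta|_Z=0 .$$
Near $p\in Z$ we have $\theta=\tau\psi_p$, where $\psi_p$ is the local primitive of $\nu$ vanishing at $p$.

Let $b$ be multiplication by $i\epsilon^{0,1}$, so that $\|b\|\le C\tau^{-2\kappa}$. Since $\alpha^{0,1}=-i\nu^{0,1}$,
$$\begin{aligned}
-\Delta_{\tau\alpha}&=2(\bar\partial-\tau\alpha^{0,1})^*(\bar\partial+\tau\alpha^{0,1})\\
&=2e^{-i\theta}(\bar\partial+b)^*e^{2i\theta}(\bar\partial-b)e^{-i\theta}.
\end{aligned}\tag{4.2}$$

### 4.2. Three lemmas

**Lemma 4.2.** *For large $\tau$ and $(0,1)$-forms $f,w\in H^1(X)$,*
$$|\langle e^{-2i\theta}f,w\rangle|\le C\tau^{-1+\kappa}\|f\|_{H^1}\|w\|_{H^1}.$$

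*Proof.* Put $m=|\eta|+\tau^{-1/2}$ and $D=\tau+|d\theta|^2$. Then $D\asymp\tau^2m^2$ and $|\nabla d\theta|\le C\tau$. Consequently
$$|\nabla\theta/D|\le\frac C{\tau m},\qquad \frac\tau D+|\operatorname{div}(\nabla\theta/D)|\le\frac C{\tau m^2}.$$
Integrate by parts once, using the identity
$$e^{-2i\theta}=D^{-1}\bigl(\tau+\tfrac i2\nabla\theta\cdot\nabla\bigr)e^{-2i\theta}.$$
This bounds the left side in the lemma by
$$C\tau^{-1}\bigl(\|f/m\|+\|\nabla f\|\bigr)\bigl(\|w/m\|+\|\nabla w\|\bigr).$$
Now $m^{-1}\le\tau^{\kappa/2}|\eta|^{\kappa-1}$, and $|\eta|^{2\kappa-2}\in L^p(M)$ for some $p>1$. Hölder's inequality and the local Sobolev embeddings, summed over the cover, give $\||\eta|^{\kappa-1}f\|\le C\|f\|_{H^1}$. The same holds for $w$, and the lemma follows. ∎

Let $P=\mathbf 1_{[0,1]}(\bar\partial\bar\partial^*)$ on $(0,1)$-forms, and let $\mathcal B=\operatorname{ran}P$. This module has finite dimension. On it, every Sobolev norm is bounded by a multiple of the $L^2$ norm.

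**Lemma 4.3.** *For $h\in\mathcal B$ and large $\tau$,*
$$\sum_{p\in\widetilde Z}|h(p)|^2\le C\tau|\langle e^{-2i\theta}h,h\rangle|+C\tau^{-1}\|h\|^2 .$$

*Proof.* The function $B(x)=\sum_{\gamma}|h(\gamma x)|^2$ on $M$ satisfies $\|B\|_{C^k}\le C_k\|h\|^2$. Away from $Z$, the closed form $d\theta/\tau$ is bounded below and has bounded derivatives, uniformly in $\tau$. Each $\psi_p$ is harmonic with a nondegenerate critical point at $p$, so its Hessian has signature zero.

Stationary phase [H, Theorems 7.7.1 and 7.7.5] therefore gives
$$\langle e^{-2i\theta}h,h\rangle=\int_Me^{-2i\theta}B=\frac\pi\tau\sum_{p\in Z}|\det\nabla^2\psi_p(p)|^{-1/2}B(p)+O(\tau^{-2})\|h\|^2 .$$
No phase factors occur, because $\theta|_Z=0$. All the coefficients are positive, which proves the lemma. ∎

Define a bounded equivariant operator, independent of $\tau$, by
$$T:\mathcal B\to L^2(X)\oplus\ell^2(\widetilde Z),\qquad Th=(\bar\partial^*h,\ h|_{\widetilde Z}).$$

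**Lemma 4.4.** *$T$ is injective. It is bounded below if $\inf\operatorname{spec}(-\Delta)>0$.*

*Proof.* The function $\bar\partial^*h$ has spectral support in $[0,2]$ for $-\Delta$. So each of its Sobolev norms is $O(\|Th\|)$.

Near each $p\in\widetilde Z$, write $\bar h=H(\zeta)\,d\zeta$ in a holomorphic coordinate centred at $p$ and lifted from $M$. Subtract from $\bar h$ all the forms
$$\chi(\zeta)\bigl(H(0)+\bar\zeta\,\partial_{\bar\zeta}H(0)\bigr)\,d\zeta,$$
where $\chi$ is a fixed cutoff equal to $1$ near $0$. Call the remainder $\xi$. Both $\xi$ and $\bar\partial\xi$ vanish on $\widetilde Z$, and
$$\|\bar h-\xi\|_{H^4}+\|\bar\partial\xi\|_{H^3}\le C\|Th\| .$$

Locally $H^3\subset C^1$. Hence division by $\eta$ is bounded from $H^3$ forms vanishing on $\widetilde Z$ to $L^2$. The function $g=\xi/\eta$ is thus locally bounded and square integrable, and $\|\bar\partial g\|\le C\|Th\|$. There are no point masses in $\bar\partial g$, because $g$ is locally bounded. It follows that $g\in H^1$ and
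$$\|dg\|=\sqrt2\,\|\bar\partial g\|\le C\|Th\|,\qquad\|h\|\le C(\|g\|+\|Th\|).$$

If $Th=0$, then $g$ is a square integrable constant on a surface of infinite area. So $g=0$ and $h=0$. If the spectrum of $-\Delta$ is bounded away from zero, then $\|g\|\le C\|dg\|$, and $T$ is bounded below. ∎

### 4.3. Proof of Proposition 4.1

Fix $\mu>0$ and let $\Pi_\mu=\mathbf 1_{[0,\mu]}(-\Delta)$. Constants may depend on $\mu$ and $R$, but not on $\tau$. Consider the module
$$\mathcal K_\tau=\{u\in\operatorname{ran}\mathbf 1_{[0,R]}(|\Delta_{\tau\alpha}|):\ \Pi_\mu e^{-i\theta}u=0\}.$$
By (D1), its dimension is at least $N_{\Delta_{\tau\alpha}}(R)-\operatorname{Tr}\Pi_\mu$.

For $u\in\mathcal K_\tau$ put
$$a=e^{-i\theta}u,\qquad f=e^{2i\theta}(\bar\partial-b)a,\qquad h=Pf .$$
By (4.2) and (4.1),
$$\|\bar\partial^*f\|\le C\|a\|+C\tau^{-2\kappa}\|f\|,\qquad\|f\|_{H^1}\le C(\|f\|+\|a\|).\tag{4.3}$$

Since $\Pi_\mu a=0$, the form $w=2\bar\partial(-\Delta)^{-1}a$ satisfies $\bar\partial^*w=a$ and $\|w\|_{H^1}\le C\|a\|$. Lemma 4.2 gives
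$$\|a\|^2=\langle e^{-2i\theta}f+ba,w\rangle\le C\bigl(\tau^{-1+\kappa}\|f\|_{H^1}+\tau^{-2\kappa}\|a\|\bigr)\|a\| .$$
Combine this with (4.3) and absorb the small terms. For large $\tau$ we get
$$\|a\|\le C\tau^{-1+\kappa}\|f\|,\qquad\|\bar\partial^*f\|\le C\tau^{-2\kappa}\|f\|,\qquad\|f\|_{H^1}\le C\|f\|.\tag{4.4}$$
It follows that
$$|\langle e^{-2i\theta}f,f\rangle|=|\langle a,(\bar\partial-b)^*f\rangle|\le C\tau^{-1-\kappa}\|f\|^2.\tag{4.5}$$

By the spectral theorem, each of $\|f-h\|$, $\|\bar\partial^*(f-h)\|$ and $\|\bar\partial^*h\|$ is at most $\|\bar\partial^*f\|$. Hence
$$\|f-h\|_{H^1}+\|\bar\partial^*h\|\le C\tau^{-2\kappa}\|f\|,$$
and $\|f\|\le2\|h\|$ for large $\tau$. Lemma 4.2 now lets us replace $f$ by $h$ in (4.5). Lemma 4.3 then gives
$$\|Th\|\le C\tau^{-\kappa/2}\|h\| .$$

The map $u\mapsto h$ is bounded and equivariant on $\mathcal K_\tau$. It is injective by (4.4) and the bound $\|f\|\le2\|h\|$. By (D1) and (D2),
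$$N_{\Delta_{\tau\alpha}}(R)\le\operatorname{Tr}\Pi_\mu+N_T(C\tau^{-\kappa/2}).$$
The last term tends to zero as $\tau\to\infty$, by Lemma 4.4 and (D3). As $\mu\to0$, the first term tends to $\dim\ker\Delta=0$.

If $\inf\operatorname{spec}(-\Delta)>0$, both terms vanish once $\mu$ is small and $\tau$ is large. ∎

**Corollary 4.5.** *Under $(*)$, $\dim\ker L=0$ for every $\Omega$ and $q$ as in §2.*

*Proof.* On $\ker L_{\tau\alpha}$ we have $\|\Delta_{\tau\alpha}u\|\le\|q\|_\infty\|u\|$. Theorem 3.1 and (D2) give
$$\dim\ker L\le N_{\Delta_{\tau\alpha}}(\|q\|_\infty),$$
and the right side tends to zero along the sequence. ∎

## 5. Hyperbolic 3-space

Let $\mathcal D\subset\mathbb H^3$ be the compact regular right-angled dodecahedron, with centre $o$. The reflections $r_1,\dots,r_{12}$ in its faces generate a discrete group $\Gamma_0$ with strict fundamental domain $\mathcal D$. The defining relations are $r_j^2=1$, together with $r_jr_l=r_lr_j$ for adjacent faces. The stabilizer of $x\in\mathcal D$ is generated by the reflections in the faces containing $x$.

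Let $\chi_j:\Gamma_0\to\{\pm1\}$ send $r_j$ to $-1$ and the other generators to $1$. The group $\Lambda=\bigcap_j\ker\chi_j$ has finite index and preserves orientation. It meets every stabilizer trivially, so it acts freely. In this section $X=\mathbb H^3$ and $M=\Lambda\backslash\mathbb H^3$.

### 5.1. Every representation of $\Gamma_0$ comes from a twist

**Lemma 5.1.** *For every representation $\rho:\Gamma_0\to GL_d(\mathbb C)$ there is a twist $\alpha$ of rank $d$ such that $U_1(\gamma x)=\rho(\gamma)U_1(x)$ for all $\gamma\in\Lambda$.*

*Proof.* Let $d_j$ be the signed distance to the plane of face $j$, positive at $o$. Choose $\delta>0$ so small that:

* the sets $\{x\in\mathcal D:d_j(x)\le\delta\}$ are disjoint for distinct non-adjacent faces;
* $d_j(o)>\delta$, and $d_l>\delta$ on the segment from $o$ to the centre of face $j$ whenever $l\ne j$.

Let $\vartheta$ be a smooth odd function on $\mathbb R$, equal to $\pi/4$ on $[\delta,\infty)$. Define
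$$t_j(wx)=\chi_j(w)\,\vartheta(d_j(x)),\qquad w\in\Gamma_0,\ x\in\mathcal D .$$

To see that $t_j$ is well defined and smooth, fix $x\in\mathcal D$. The function $\vartheta\circ d_j$ is odd under $r_j$. It is even under reflections in faces adjacent to face $j$, because the angles are right. It is constant near $x$ if $x$ lies on any other face. So near $x$ it transforms by $\chi_j$ under the stabilizer of $x$, and hence it agrees with $t_j$ there.

Put
$$\alpha=i\sum_j\rho(r_j)\,dt_j .$$
This form is closed and $\Lambda$-invariant. If the supports of $dt_j$ and $dt_l$ meet, then $\rho(r_j)$ and $\rho(r_l)$ commute. Thus $\alpha\wedge\alpha=0$, and $d+z\alpha$ is flat for every $z$. Since $X$ is simply connected, $\alpha$ is a twist.

Along the segment from $wo$ to $wr_jo$, only $t_j$ varies, and it changes by $-\chi_j(w)\pi/2$. Since $\rho(r_j)^2=1$, the function $U_1$ is multiplied on the right by
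$$\exp\bigl(-\tfrac{i\pi}2\chi_j(w)\rho(r_j)\bigr)=-i\chi_j(w)\rho(r_j).$$

Follow a word representing $\gamma\in\Lambda$. Each letter $r_j$ occurs an even number of times, and its occurrences contribute the scalars $-i,+i,-i,\dots$ in turn. These scalars multiply to $1$, so $U_1(\gamma o)=\rho(\gamma)$. The lemma follows from uniqueness for $dU=U\alpha$. ∎

### 5.2. Holomorphic representations

Let $G=PSL_2(\mathbb C)$, and let $K=PSU(2)$ be the stabilizer of $o$. For $s\in\mathbb N$, let $\rho_s$ be the holomorphic representation of $G$ on $V_s=\operatorname{Sym}^{2s}\mathbb C^2$, with a $K$-invariant inner product. It has dimension $2s+1$ and *remains irreducible on $K$*.

The $L^2$ sections of the Hermitian bundle $G\times_KV_s$ form the space
$$\mathcal H_s=\{F\in L^2(G;V_s):F(gk)=\rho_s(k)^{-1}F(g)\}.$$

Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Let $X_j$ and $Y_j$ be the real left-invariant vector fields on $G$ given by $\sigma_j/2$ and $i\sigma_j/2$. The operator
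$$\mathcal C=\sum_{j=1}^3(X_j+iY_j)^2$$
is the antiholomorphic Casimir operator, and it is bi-invariant.

We have $[X_j,Y_j]=0$, and $Y_j$ annihilates right $K$-invariant functions. So on such functions $\mathcal C=\sum X_j^2=\Delta$. Also, each $X_j+iY_j$ annihilates the holomorphic function $\rho_s(g)^{-1}$. Hence, for $w:\mathbb H^3\to V_s$,
$$\mathcal C\bigl(\rho_s(g)^{-1}w(go)\bigr)=\rho_s(g)^{-1}(\Delta w)(go).\tag{5.1}$$
Write $\mathcal C_s$ for the closed operator defined by $\mathcal C$ on $\mathcal H_s$. By (5.1) it is uniformly elliptic, so its minimal and maximal domains both equal $H^2$.

**Lemma 5.2.** *$N_{\mathcal C_s}(R)\le C(1+R)^2$, with $C$ independent of $s$ and $R$.*

*Proof.* We use the Gelfand–Naimark Plancherel theorem [Kn, Chapters II and XI]. It states that
$$L^2(G)=\int^\oplus\mathcal H_\pi^*\otimes\mathcal H_\pi\,d\mu(\pi).$$
Here $\pi=\pi_{m,\xi}$, with $m\in\mathbb Z$ and $\xi>0$, runs over the unitary principal series. The representation $\pi_{m,\xi}$ is unitarily induced from the character
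$$\operatorname{diag}(e^{(t+i\phi)/2},e^{-(t+i\phi)/2})\mapsto e^{i\xi t+im\phi},$$
and $d\mu=c\,(m^2+\xi^2)\,d\xi$ for each $m$.

On $\pi_{m,\xi}$ the operator $\mathcal C$ is the scalar $(i\xi-m)^2-1$, whose modulus is at least $m^2+\xi^2-1$. Thus $\mathcal C_s$ is multiplication by this scalar on
$$\mathcal H_s=\int^\oplus\mathcal H_\pi^*\otimes(\mathcal H_\pi\otimes V_s)^K\,d\mu(\pi).$$

The projection onto a set $I$ of representations has trace
$$\operatorname{vol}(M)\int_I\dim_{\mathbb C}(\mathcal H_\pi\otimes V_s)^K\,d\mu(\pi).$$
All weights of $K$ on $V_s$ have multiplicity one. By Frobenius reciprocity, the integrand is therefore at most $1$. Hence
$$N_{\mathcal C_s}(R)\le\operatorname{vol}(M)\,\mu\{m^2+\xi^2\le R+1\}\le C(1+R)^2 .\qquad∎$$

By complex conjugation, the same bound holds for $\overline{\mathcal C}_s$ on the bundle defined by $\bar\rho_s$.

**Corollary 5.3.** *For this $\Lambda$, $\dim\ker L=0$ for every $\Omega$ and $q$ as in §2.*

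*Proof.* The group $\operatorname{Isom}(\mathbb H^3)$ is the extension of $G$ by complex conjugation. Induce $\rho_s$ to this group. We obtain a representation $\rho$ of dimension $2(2s+1)$, with $\rho|_G=\rho_s\oplus\bar\rho_s$. Let $\alpha$ be the twist that Lemma 5.1 associates with $\rho|_{\Gamma_0}$.

The matrix function $\rho(g)^{-1}U_1(go)$ is left $\Lambda$-invariant. Since $\Lambda\backslash G$ is compact, this function and its inverse are bounded together with their derivatives. Therefore
$$u\longmapsto F,\qquad F(g)=\rho(g)^{-1}U_1(go)\,u(go),$$
is an equivariant isomorphism onto $L^2(\Omega;\mathcal H_s\oplus\overline{\mathcal H}_s)$ that preserves $H^2$. Its norm depends on $s$, but by (D1) it preserves dimensions.

By (2.1) and (5.1), it carries $\ker L_\alpha$ to a module on which
$$(\mathcal C_s\oplus\overline{\mathcal C}_s)F=qF.$$
Theorem 3.1, (D2) and Lemma 5.2 now give
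$$2(2s+1)\dim\ker L\le\dim\ker L_\alpha\le2C(1+\|q\|_\infty)^2 .$$
Let $s\to\infty$. ∎

## 6. Proofs of the main theorems

**Proof of Theorem A.** For the universal cover, pass to the orientation cover of $M$ if necessary. Then $(*)$ holds. Apply Corollary 4.5 with $\Omega$ a point and $q=V-\lambda$, for each $\lambda\in\mathbb C$. ∎

**Proof of Theorem B.** We prove part 3 first. For $n=2$, restrict the action on $\Omega$ to the fundamental group of any closed oriented hyperbolic surface. For $n=3$, restrict it to the group $\Lambda$ of §5. Then apply Corollary 4.5 or Corollary 5.3 to $q=V-\lambda$.

For part 1, let $\Gamma$ be the lattice, and choose a bounded $\Gamma$-invariant Borel representative of $V$. Take $\Omega=\operatorname{Isom}(\mathbb H^n)/\Gamma$ with its invariant probability measure, and put $V_{g\Gamma}(x)=V(g^{-1}x)$. Every operator $-\Delta+V_\omega$ is unitarily equivalent to $-\Delta+V$. By part 3, no $\lambda$ is an eigenvalue.

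For part 2, write the metric as $\phi^4g_0$ with $g_0$ hyperbolic. If $u$ is an eigenfunction with eigenvalue $\lambda$, then $w=\phi u\in H^2(\mathbb H^3)$ solves
$$-\Delta_{g_0}w+\bigl(\phi^{-1}\Delta_{g_0}\phi+\phi^4(V-\lambda)\bigr)w=0 .$$
The potential is bounded and periodic, so $w=0$ by part 1. ∎

**Proof of Theorem C.** We use subharmonicity, in the spirit of Craig and Simon [CS]. Let $\alpha=d\varphi$ be as in §4, and let $q=V-\lambda$. All constants below are uniform for $|\lambda|\le E_0$.

Since the deck group is nonamenable, Brooks's theorem [Br] gives $\inf\operatorname{spec}(-\Delta)>0$. By Proposition 4.1 we can fix $\tau>0$ with
$$\|\Delta_{\tau\alpha}u\|\ge(\|V\|_\infty+E_0+1)\|u\|\qquad(u\in H^2).$$
Then $\|L_{\tau\alpha}u\|\ge\|u\|$, and the elliptic estimate gives $\|L_{\tau\alpha}u\|\ge c\|u\|_{H^2}$.

Make the reduction of §3.1 with $r=2\tau$, using one projection $Q$ for all $\lambda$. By (3.1), $S(\tau)$ is uniformly bounded below. So the function
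$$\Phi(z)=\operatorname{Tr}\log|S(z)|$$
satisfies $\Phi(\tau)\ge-C$, and $\Phi\le C$ on $|z|\le2\tau$.

The function $\Phi$ is subharmonic. Indeed, it is the decreasing limit of $\frac12\operatorname{Tr}\log(S^*S+t)$ as $t\downarrow0$, and
$$\partial_z\partial_{\bar z}\operatorname{Tr}\log(S^*S+t)=t\operatorname{Tr}\bigl((S^*S+t)^{-1}S'^*(SS^*+t)^{-1}S'\bigr)\ge0 .$$

Let $\delta=N_L(\varepsilon)$, which is the quantity to be bounded. For imaginary $z$ we have $L_{z\alpha}=e^{-z\varphi}Le^{z\varphi}$. This unitary conjugation preserves equivariance and the trace, because $\varphi\circ\gamma-\varphi$ is constant. Hence $N_{L_{z\alpha}}(\varepsilon)=\delta$.

Since $\|(1-\Delta)^{-1}\|\le1$, it follows that $N_{A(z)}(\varepsilon)\ge\delta$. For small $\varepsilon$, (3.1) then gives $N_{S(z)}(C\varepsilon)\ge\delta$. Therefore
$$\Phi(z)\le C-\delta\log(1/\varepsilon)\qquad(z\in i\mathbb R,\ |z|\le2\tau).$$

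Let $c_0>0$ be the harmonic measure at $\tau$ of the diameter of the half-disc $\{|z|<2\tau,\ \operatorname{Re}z>0\}$. The maximum principle gives
$$-C\le\Phi(\tau)\le C-c_0\,\delta\log(1/\varepsilon).$$
This proves the bound for small $\varepsilon$. For the remaining $\varepsilon\le\frac12$, enlarge $C$. ∎
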